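\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
{\theorembodyfont{\upshape}\newtheorem{example}[lemma]{Example}}
{\theorembodyfont{\upshape}\newtheorem{note}[lemma]{Note}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\rme}{{\rm e}}
\newcommand{\rmd}{\,{\rm d}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cE}{{\cal E}}
\newcommand{\tr}{{\rm tr}\,}
\renewcommand{\Re}{{\rm Re}\,}
\newcommand{\Proof}{\underbar{Proof}{\hskip 0.1in}}
\title{ELLIPTIC SYSTEMS WITH\\ MEASURABLE COEFFICIENTS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We find the leading spectral asymptotics of the non-self-adjoint system
$Lf=A(x)f'$ on an interval for every Hermitian coefficient $A$ whose
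inverse is integrable. The formula of Weyl type proposed by Davies
becomes correct once it is minimized over deformations of the path
$\int A^{-1}$ through commuting matrices. The same deformations account
for all the non-uniqueness in the inverse problem. For two components the
answer is the length that remains when the tree-like parts of the path
are erased. We apply our methods to the signature of a rectifiable path.
We prove the length conjecture for all reasonable tensor norms, determine
which tensor series are signatures, and prove the conjecture of Lyons and
Sidorova in its corrected form.
\par
keywords: eigenvalues, non-self-adjoint operators, inverse spectral
theory, exponential type, $\R$-trees, path signature.
\end{abstract}

\section{Introduction}

Let $A(x)$ be an invertible Hermitian $n\times n$ matrix for almost every
$x\in(\alpha,\beta)$, and assume only that $B:=A^{-1}$ is integrable. We
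study the eigenvalues of the system
\[
(Lf)(x):=A(x)f'(x)
\]
under the boundary conditions $Sf(\alpha)+Tf(\beta)=0$, where $S$ and $T$
are $n\times n$ matrices. The equation $Lf=zf$ says that $f'=zBf$. Its
solutions satisfy $f(\beta)=U(z)f(\alpha)$, where the \emph{transfer
matrix} $U$ is entire, so the eigenvalues are the zeros of
\[
F(z):=\det(S+TU(z)).
\]
We write $N(E)$ for the number of zeros with $|z|\le E$, counted with
multiplicity.

\begin{example}\label{dir}
The Dirichlet conditions of rank $k$ require $f(\alpha)$ to lie in the
span of independent vectors $u_1,\dots,u_k$, and $f(\beta)$ to be
orthogonal to independent vectors $w_1,\dots,w_k$. We may then take
$F(z)=\det(\langle U(z)u_i,w_j\rangle)$.
\end{example}

For piecewise constant complex coefficients, Davies \cite{dav} obtained
generic asymptotics of the form
\begin{equation}
N(E)\sim\frac{E}{2\pi}\int_\alpha^\beta b(B(x))\rmd x,\label{weyl}
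\end{equation}
where $b(B)$ is the perimeter of a convex set built from the eigenvalues
of $B$. He conjectured an extension to piecewise continuous coefficients,
and asked how far the spectrum determines the operator. He analyzed the
hyperbolic case, in which the eigenvalues of $A$ are real, only in part,
and he observed that cancellation can make the spectrum equal to $\C$.
Weyl laws have since been proved almost surely for smooth systems with
random lower order terms, \cite{bm,bms}. Ishkin \cite{ish} has related the
localization of the spectrum of a Sturm--Liouville operator on a curve to
meromorphic continuation of its potential. Neither approach says what
happens for a given rough coefficient.

We settle the direct and the inverse question for every Hermitian
coefficient. The answers depend upon the path
\[
X(x):=\int_\alpha^x B(y)\rmd y
\]
in the space of Hermitian matrices. Call two paths equivalent if one can be
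deformed into the other, with fixed ends, so that the velocity of the
deformation always commutes with the velocity along the path. Two
coefficients have the same eigenvalues for all boundary conditions if and
only if their paths are equivalent (Theorem~\ref{equiv}), and each class
has a unique normal form (Theorem~\ref{normal}). For every $A$ and generic
boundary conditions, (\ref{weyl}) holds once the integral is minimized over
the class of $X$ (Theorem~\ref{asymp}). For $n=2$ we evaluate the minimum,
and treat all Dirichlet conditions (Theorem~\ref{two}). Our remainders are
$o(E)$, and we do not treat non-Hermitian coefficients.

The Taylor coefficients of $U$ are iterated integrals of $X$, so the growth
of $U$ is bound up with that of the signature of a path. Hambly and Lyons
\cite{hl} proved that the signature determines a rectifiable path up to
tree-like pieces, and asked which tensor series are signatures. They also
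recovered the length of a sufficiently smooth path from the decay of its
signature. It is conjectured in \cite{cln} that this is possible for every
reduced rectifiable path. The cases known to us include $C^1$ paths,
\cite{lx}, and planar paths under a strengthened form of reducedness,
\cite{bg2}. Lyons and Sidorova \cite{ls} conjectured that only straight
lines have an entire logarithmic signature. One must also admit conjugates
of lines, and partial results are given in \cite{ls,bgw}. We solve these
three problems in Section~7.

Some of our tools are classical. The representation of an inner matrix
function by a multiplicative integral is due to Potapov \cite{pot}, and
the criterion for its uniqueness to Brodskii and Kisilevskii,
\cite{bro,ad}. We identify the group of transfer matrices with a space of
non-archimedean norms in the sense of Goldman and Iwahori \cite{gi}, by a
factorization like the one used for loop groups, \cite{ps}. The use of
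negative curvature to study signatures comes from \cite{hl}. The
observation that drives most of our lower bounds is that $U$ is unitary on
the imaginary axis, so that its growth at infinity controls its derivative
at the origin.

\section{The matrix $U(z)$}

By a path we mean a Lipschitz map from a compact interval to a
finite-dimensional real vector space, considered up to translation. A
change of parameter does not affect $U$, so we may suppose that $X$ is a
path on $[0,1]$ with $X(0)=0$. From now on $B=X'$ need not be invertible.
We write $U_X$ for the transfer matrix, $X*Y$ for $X$ followed by $Y$, and
$X^{-1}$ for $X$ run backwards. The eigenvalues of a Hermitian matrix $B$
are $\lambda_1(B)\ge\dots\ge\lambda_n(B)$, and $s_k(B)$ is the sum of the
first $k$ of them.

Let $H^2$ and $H^\infty$ be the Hardy spaces of the half-plane $\Re z>0$,
and let $\cN\supset H^2$ be the field of quotients of $H^\infty$. The
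canonical factorization of a non-zero $f\in\cN$ contains a factor
$\rme^{cz}$ with $c$ real. We call $v(f):=c$ the mean type of $f$, and put
$v(0)=-\infty$. The following facts are standard, \cite{db,lev}.

\begin{itemize}
\item[(a)] $v(fg)=v(f)+v(g)$ and $v(f+g)\le\max\{v(f),v(g)\}$.
\item[(b)] If $0\ne f\in H^p$, where $p=2$ or $\infty$, then $v(f)\le0$ and
$\rme^{-v(f)z}f\in H^p$. Consequently, if $f\in\cN$ and $v(f)\le0$, then
$qf\in H^\infty$ for some $q\in H^\infty$ with $v(q)=0$.
\item[(c)] If $f$ is entire of exponential type and $|f|\le1$ on the
imaginary axis, then $f\in\cN$,
$v(f)=\limsup_{x\to+\infty}x^{-1}\log|f(x)|$, and
$|f(z)|\le\rme^{v(f)\Re z}$ for $\Re z\ge0$.
\item[(d)] (Cartwright--Levinson) If $f\ne0$ is as in (c) and
$\check f(z):=f(-z)$, then $f$ has $(v(f)+v(\check f))E/\pi+o(E)$ zeros in
$|z|\le E$.
\end{itemize}
For a vector or matrix with entries in $\cN$ we define $v$ to be the largest
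mean type of an entry. Then $v(PQ)\le v(P)+v(Q)$.

Let $\cG$ be the set of entire matrix functions $M$ of exponential type
which are unitary on the imaginary axis and satisfy $M(0)=I$. It is a group,
because $M(z)^{-1}=M(-\overline z)^*$. The exterior powers $\wedge^kM$
belong to the corresponding groups in other dimensions. We put
\[
|M|:=\max\{v(M),v(M^{-1})\},\qquad d(M,N):=|NM^{-1}|.
\]

\begin{lemma}\label{basic}
The function $d$ is a metric on $\cG$. If $M\in\cG$ then $M'(0)$ is
Hermitian,
\begin{equation}
s_k(M'(0))\le v(\wedge^kM),\qquad \|M'(0)\|\le|M|,\label{lower}
\end{equation}
and there is an absolute constant $C$ such that
\begin{equation}
\|M(z)-I-zM'(0)\|\le C|M|^2|z|^2\quad\mbox{if }|M|\,|z|\le1.\label{rem}
\end{equation}
If $X$ is a Hermitian path then $U_X\in\cG$ and
\begin{equation}
v(\wedge^kU_X)\le\int s_k(X'),\qquad |U_X|\le\int\|X'\|.\label{upper}
\end{equation}
\end{lemma}

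\Proof Applying (c) to $\langle Mu,w\rangle$ for unit vectors $u,w$ gives
\begin{equation}
\|M(z)\|\le\rme^{v(M)\Re z}\quad\mbox{for }\Re z\ge0.\label{pl}
\end{equation}
The same bound for $M^{-1}$ then shows that $\|M(z)\|\le\rme^{|M||z|}$ for
all $z$. Hence $|M|=0$ only if $M=I$, and $d$ is a metric. Cauchy's
estimates on the circle of radius $2/|M|$ give (\ref{rem}).

Unitarity on the imaginary axis makes $M'(0)$ Hermitian. Letting $z$
decrease to $0$ through real values in (\ref{pl}) gives
$\lambda_1(M'(0))\le v(M)$. We obtain (\ref{lower}) by applying this to
$\wedge^kM$ and to $M^{-1}$.

If $f'=zBf$ then $(\|f\|^2)'=2\Re z\,\langle Bf,f\rangle$. This shows that
$U_X\in\cG$, and that $v(U_X)\le\int\lambda_1(X')$. We apply the last bound
to $X^{-1}$ and to the system induced on $\wedge^k\C^n$.

\begin{lemma}\label{lip}
Let $t\mapsto M_t$ be a Lipschitz map from $[0,1]$ to $\cG$. Then
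$X(t):=M_t'(0)$ is a Hermitian path and $U_X=M_1M_0^{-1}$.
\end{lemma}

\Proof The derivative of $M_tM_s^{-1}$ at $z=0$ is $X(t)-X(s)$, so $X$ is
Lipschitz by (\ref{lower}). For fixed $z$, (\ref{rem}) gives
\[
M_t(z)M_s(z)^{-1}=I+z(X(t)-X(s))+O(|t-s|^2).
\]
Hence $M_t(z)$ is Lipschitz in $t$, and $\partial_tM_t=zX'(t)M_t$ almost
everywhere.

\section{Factorization}

Let $\cK$ be the group of all $Q\in GL_n(\cN)$ such that $v(Q)\le0$ and
$v(Q^{-1})\le0$. Multiplication by an element of $\cK$ does not change $v$
or $v\circ\wedge^k$.

\begin{lemma}\label{smith}
Every $P\in GL_n(\cN)$ can be written as $P=Q_1\rme^{zD}Q_2$, where
$Q_1,Q_2\in\cK$ and $D$ is a real diagonal matrix with entries
$\tau_1\ge\dots\ge\tau_n$. Moreover $v(\wedge^kP)=s_k(D)$.
\end{lemma}

\Proof We use Gaussian elimination, always taking as pivot a remaining
entry of largest mean type. All the row and column operations then lie in
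$\cK$. Each diagonal entry of the result is an exponential times a function
of mean type zero. The last statement holds for $\rme^{zD}$, and hence for
$P$.

\medskip
We call $\tau_1,\dots,\tau_n$ the \emph{exponents} of $P$.

\begin{lemma}\label{fact}
For every $P\in GL_n(\cN)$ there is exactly one $[P]\in\cG$ such that
$P[P]^{-1}\in\cK$.
\end{lemma}

\Proof Uniqueness holds because $\cG\cap\cK=\{I\}$. To prove existence we
may multiply $P$ by $\rme^{cz}$ with $c$ real, and by a scalar of mean type
zero. By (b) we may therefore assume that $v(P^{-1})=0$ and that
$\rme^{-az}P$ has entries in $H^\infty$ for some $a\ge0$. Writing $H^2$ also
for the $\C^n$-valued space, put
\[
\cM:=\{f\in H^2:Pf\in H^2\}.
\]
This is the inverse image of $\rme^{-az}H^2$ under a bounded operator, so it
is closed. It is invariant under multiplication by scalars in $H^\infty$,
and it contains $\rme^{-az}H^2$. By the Beurling--Lax theorem \cite{lax},
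$\cM=\Theta H^2$, where $\Theta$ is a bounded analytic $n\times n$ matrix
with unitary boundary values.

The inclusion $\rme^{-az}H^2\subseteq\Theta H^2$ implies that
$\rme^{-az}\Theta^{-1}$ is bounded and analytic. The formula
$\Theta(-\overline z)=(\Theta(z)^*)^{-1}$ therefore extends $\Theta$ to an
entire function of exponential type. After multiplication on the right by a
constant unitary matrix we have $\Theta\in\cG$.

Since $P\Theta H^2\subseteq H^2$ we have $v(P\Theta)\le0$. By (b) there is a
scalar $q\in H^2$ with $v(q)=0$ such that the columns of $qP^{-1}$ lie in
$H^2$. They then lie in $\cM$, so $v(\Theta^{-1}P^{-1})\le0$. Thus
$[P]=\Theta^{-1}$ has the required property.

\medskip
The next inequality is an exact counterpart of the avalanche principle of
\cite{gs}.

\begin{lemma}\label{aval}
If $n\ge2$ and $P,Q,R\in GL_n(\cN)$ then
\[
v(PQ)+v(QR)\le\max\{v(PQR)+v(Q),\ v(P)+v(R)+v(\wedge^2Q)\}.
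\]
\end{lemma}

\Proof By Lemma~\ref{smith} we may take $Q=\rme^{zD}$. Let $p_i$ be the
columns of $P$ and $r_j$ the rows of $R$. The left side is the largest of
the numbers $v(p_i)+\tau_i+\tau_j+v(r_j)$. If $(i,j)\ne(1,1)$ then this
number is at most $v(P)+v(R)+\tau_1+\tau_2$. For the remaining one we use
$\rme^{\tau_1z}p_1r_1=PQR-\sum_{i\ge2}\rme^{\tau_iz}p_ir_i$, which gives
\[
v(p_1)+\tau_1+v(r_1)\le\max\{v(PQR),\ v(P)+v(R)+\tau_2\}.
\]
Adding $\tau_1=v(Q)$ completes the proof.

\section{Inverse Spectral Theory}

We first show that every transfer matrix comes from one distinguished
coefficient. The existence of some coefficient follows from Potapov's
theorem, and uniqueness in the case $\tau_1>\tau_2=\dots=\tau_n=0$
corresponds to the theorem of Brodskii and Kisilevskii.

\begin{theorem}\label{normal}
Let $M\in\cG$ have exponents $\tau_1,\dots,\tau_n$. There is exactly one
Hermitian path $Y$ on $[0,1]$ such that $U_Y=M$ and $Y'(t)$ has the
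eigenvalues $\tau_1,\dots,\tau_n$ for almost every $t$.
\end{theorem}

\Proof Write $M=Q_1\rme^{zD}Q_2$ and put $M_t:=[\rme^{tzD}Q_2]$. Then
$M_0=I$, $M_1=M$ and $M_tM_s^{-1}\in\cK\,\rme^{(t-s)zD}\cK$. By
Lemma~\ref{lip}, $Y(t):=M_t'(0)$ is a path with $U_Y=M$. The bound
(\ref{lower}) gives $s_k(Y')\le s_k(D)$ almost everywhere, while
(\ref{upper}) gives $s_k(D)\le\int s_k(Y')$. Hence $s_k(Y')=s_k(D)$ almost
everywhere, for every $k$.

Now take any path with the stated properties, and let $N_t$ be the transfer
matrix of its restriction to $[0,t]$. Elimination by rows produces $Q\in\cK$
such that $R:=QN_tQ_2^{-1}$ is upper triangular. Then
$P:=\rme^{zD}R^{-1}=Q_1^{-1}MN_t^{-1}Q^{-1}$ is also upper triangular, and
by (\ref{upper})
\[
v(\wedge^kR)\le ts_k(D),\qquad v(\wedge^kP)\le(1-t)s_k(D).
\]
The leading $k\times k$ minors of $P$ and $R$ have product $\rme^{zs_k(D)}$,
so that of $P$ has mean type exactly $(1-t)s_k(D)$. Consideration of the
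minor of $P$ with rows $1,\dots,k$ and columns $1,\dots,k-1,j$ now gives
$v(P_{kj})\le(1-t)\tau_k$. Thus $\rme^{-(1-t)zD}P$ has mean type at most
zero, and its determinant has mean type zero. It lies in $\cK$ by Cramer's
rule. Therefore $R\in\cK\,\rme^{tzD}$, which means that $N_t=M_t$.
Differentiation at $z=0$ shows that the path is $Y$.

\medskip
For Hermitian paths on $[0,1]$ starting at $0$, we write $X\sim Y$ if there
is a Lipschitz Hermitian function $Z$ on $[0,1]^2$ such that $Z(s,0)=X(s)$,
$Z(s,1)=Y(s)$, the values $Z(0,t)$ and $Z(1,t)$ do not depend on $t$, and
\begin{equation}
\partial_sZ\,\partial_tZ=\partial_tZ\,\partial_sZ\quad
\mbox{almost everywhere.}\label{comm}
\end{equation}

\begin{theorem}\label{equiv}
The following are equivalent.
\begin{itemize}
\item[\rm(i)] The systems defined by $X$ and $Y$ have the same eigenvalues
for every choice of $S$ and $T$.
\item[\rm(ii)] $U_X=U_Y$.
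\item[\rm(iii)] $X\sim Y$.
\end{itemize}
\end{theorem}

\Proof A boundary condition selects a subspace of $\C^{2n}$, and $z$ is an
eigenvalue when this subspace meets the graph of $U(z)$ non-trivially. If
two graphs differ, then some complement of one meets the other. Hence (i)
and (ii) are equivalent.

Let $Z$ be any Lipschitz matrix function on the square and $\Omega$ a
rectangle in it. The transfer matrix of the closed path
$Z|_{\partial\Omega}$ has no linear term in $z$, and its quadratic
coefficient is
\begin{equation}
\oint_{\partial\Omega}({\rm d}Z)Z=
-\iint_\Omega(\partial_sZ\,\partial_tZ-\partial_tZ\,\partial_sZ)
\rmd s\rmd t.\label{stokes}
\end{equation}
This is Stokes' formula, which extends to Lipschitz functions by
mollification.

Suppose that (iii) holds, fix $z$, and cut the square into $m^2$ equal
squares. By (\ref{stokes}) the transfer matrix around each is
$I+O(m^{-3})$. The two routes from $(0,0)$ to $(1,1)$ along the boundary
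have transfer matrices $U_X$ and $U_Y$. One passes from one route to the
other through $m^2$ monotone staircases, crossing one small square at a
time. The staircases have bounded length, so $U_X(z)-U_Y(z)=O(m^{-1})$. This
proves (ii).

For the converse we associate with $M\in\cG$ the function $\nu_M(f):=v(Mf)$
of $0\ne f\in\cN^n$. We have
\begin{equation}
d(M,N)=\sup_f|\nu_M(f)-\nu_N(f)|.\label{norms}
\end{equation}
The family of these functions is closed under adding a constant $c$, which
replaces $M$ by $\rme^{cz}M$. It is also closed under taking maxima. Indeed,
if $NM^{-1}=Q_1\rme^{zD}Q_2$ and $D_+$ is the positive part of $D$, then
\[
\max\{\nu_M(f),\nu_N(f)\}=v(\rme^{zD_+}Q_2Mf),
\]
so the maximum is the function associated with $[\rme^{zD_+}Q_2M]$.

Assume (ii), and let $M_s$ and $N_s$ be the transfer matrices of $X$ and $Y$
on $[0,s]$. They are Lipschitz in $s$ by (\ref{upper}). Choose $a>0$ with
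$d(M_s,N_s)\le a$ for all $s$. For $|t|\le a$ define $W(s,t)\in\cG$ by
\[
\nu_{W(s,t)}=\max\{\nu_{M_s},\,\nu_{N_s}+t\}-\max\{t,0\}.
\]
By (\ref{norms}), $W$ is Lipschitz, $W(s,-a)=M_s$ and $W(s,a)=N_s$. It does
not depend on $t$ when $s=0$ or $s=1$, because $M_s=N_s$ there. Let $Z(s,t)$
be the derivative of $W(s,t)$ at $z=0$. By Lemma~\ref{lip} the transfer
matrix of $Z$ around any rectangle is $I$. Hence (\ref{stokes}) vanishes for
every rectangle, which gives (\ref{comm}). Rescaling $t$ yields (iii).

\begin{note}
The proof that (iii) implies (ii) does not require the matrices to be
Hermitian. When $B$ is analytic, a deformation of the interval in the
complex plane satisfies (\ref{comm}), so the familiar shifting of contours
is a special case. We do not know whether (ii) implies (iii) for general
complex coefficients.
\end{note}

\section{Spectral Asymptotics}

We consider two kinds of boundary conditions. For the Dirichlet conditions
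of rank $k$ we put $h(B):=s_k(B)$. For general $S$ and $T$ we put
$h(B):=\max_{0\le k\le n}s_k(B)$, where $s_0=0$. In both cases we define
\[
b(B):=2h(B)+2h(-B).
\]
This is the perimeter of the degenerate polygon $[-h(-B),h(B)]$. It equals
$2(\lambda_1-\lambda_n)$ for Dirichlet conditions of rank one and
$2\sum_j|\lambda_j|$ for general conditions, and these are the two densities
in \cite{dav}. By \emph{generic} we mean outside a proper algebraic subset
of the parameters $(u_i,\overline{w_j})$ or $(S,T)$.

\begin{theorem}\label{asymp}
Let $B$ be any integrable Hermitian coefficient and $X$ its path. For generic
boundary conditions of either kind,
\begin{equation}
N(E)=\frac{E}{2\pi}\min_{Y\sim X}\int_0^1b(Y'(t))\rmd t+o(E)\label{main}
\end{equation}
as $E\to\infty$. The minimum is attained by the path of
Theorem~\ref{normal}. For every other boundary condition of the same kind,
either the spectrum is $\C$ or $N(E)/E$ tends to a limit no larger than the
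generic one.
\end{theorem}

\Proof Let $D$ be the matrix of exponents of $U=U_X$. Let $\cE$ be the
complex linear span of the $k\times k$ minors of $U$ in the Dirichlet case,
and of all minors, including the empty one, in the general case. Then
$F\in\cE$ by the Cauchy--Binet formula. Each of these minors occurs as $\pm
F$ for a suitable coordinate boundary condition.

The maximum of $v$ on $\cE$ is $h(D)$ by Lemma~\ref{smith}. By (a), the
elements of smaller mean type form a proper linear subspace of $\cE$. Since
$F$ is a polynomial in the parameters and its values span $\cE$, we have
$v(F)\le h(D)$, with equality generically.

For real $x$ we have $U(-x)^*=U(x)^{-1}$. Hence $U(-z)=U_{-X}(z)$ has the
same exponents as $\rme^{-zD}$, and $v(\check F)\le h(-D)$, again with
equality generically. It follows from (d) that $N(E)/E$ converges whenever
$F\ne0$, that the limit is at most $b(D)/2\pi$, and that generically it
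equals this number.

If $Y\sim X$ then $U_Y=U$ by Theorem~\ref{equiv}. Applying (\ref{upper}) to
$Y$ and $-Y$ gives $b(D)\le\int b(Y')$. The path of Theorem~\ref{normal} is
equivalent to $X$ by Theorem~\ref{equiv}, and for it equality holds.

\medskip
Thus (\ref{weyl}) fails for generic boundary conditions exactly when the
path can be shortened by a commuting deformation.

\begin{example}
If $B$ is diagonal then $X$ is equivalent to a straight segment, and the
minimum is $b(\int B)$. Suppose that $n=2$ and that the difference of the
two diagonal entries changes sign. Then (\ref{weyl}) fails for the Dirichlet
conditions of rank one, however smooth $A$ may be.
\end{example}

The following condition prevents any shortening. It concerns only mean
oscillation, so it allows unbounded and nowhere continuous coefficients. For
an interval $J$ let $B_J$ be the average of $B$ over $J$, and put
$\omega(J):=\int_J\|B-B_J\|$.

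\begin{theorem}
Suppose that $\lambda_1(B)-\lambda_2(B)\ge c$ and
$\lambda_{n-1}(B)-\lambda_n(B)\ge c$ almost everywhere. Suppose also that
$\omega(J)\le\varepsilon|J|$ for all short enough intervals $J$, where
$4\varepsilon<c$. Then (\ref{weyl}) holds for generic Dirichlet conditions
of rank one.
\end{theorem}

\Proof It is enough to show that $v(U)=\int\lambda_1(B)$, since the same
argument applies to $-B$. By Lemma~\ref{basic} the transfer matrix $U_J$ of
any interval satisfies
\[
\int_J\lambda_1(B)-\omega(J)\le\lambda_1\Big(\int_JB\Big)\le v(U_J)
\le\int_J\lambda_1(B).
\]
Divide $(\alpha,\beta)$ into intervals $J_1,J_2,\dots$ of small length
$\delta$, with transfer matrices $U_1,U_2,\dots$. Put
$l_j=\int_{J_j}\lambda_1(B)$, $P_0=I$ and $P_j=U_jP_{j-1}$. Also put
$\omega_1=\omega(J_1)$ and $\omega_j=\omega(J_{j-1}\cup J_j)$ for $j\ge2$.
We claim that
\begin{equation}
v(P_j)-v(P_{j-1})\ge l_j-\omega_j.\label{step}
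\end{equation}
This is true for $j=1$. If it holds for $j$ then, because
$\omega_j+\omega_{j+1}<c\delta$,
\begin{align*}
v(U_{j+1}U_j)+v(P_j)&\ge v(P_{j-1})+l_{j+1}+2l_j-\omega_j-\omega_{j+1}\\
&>v(P_{j-1})+v(U_{j+1})+v(\wedge^2U_j).
\end{align*}
Lemma~\ref{aval} therefore gives
$v(U_{j+1}U_j)+v(P_j)\le v(P_{j+1})+l_j$, which implies (\ref{step}) for
$j+1$. We now sum over $j$. Since $B$ is integrable, $\sum_j\omega_j\to0$ as
$\delta\to0$.

\section{Systems with Two Components}

For $n=2$ the minimum in (\ref{main}) can be found without any further
hypothesis. We need some facts about paths $\gamma$ in a finite-dimensional
space $V$. The \emph{signature} of $\gamma$ is the series
$g_\gamma=(1,g_1,g_2,\dots)$, where
\[
g_m:=\int_{t_1<\dots<t_m}{\rm d}\gamma(t_1)\otimes\dots\otimes
{\rm d}\gamma(t_m)\in V^{\otimes m}.
\]
It satisfies $g_{\gamma*\gamma'}=g_\gamma g_{\gamma'}$, and $g_X$ determines
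$U_X$ through the Peano series. A path is \emph{tree-like} if it factors
continuously through a loop in an $\R$-tree. It is \emph{reduced} if no
non-constant arc of it is tree-like, and we then parametrize it by length.
The theorem of Hambly and Lyons \cite{hl}, in the form given in
\cite{bgly}, states that $g_\gamma=1$ if and only if $\gamma$ is tree-like,
and that every path has the same signature as exactly one reduced path, its
\emph{reduction}.

It follows that if $\gamma$ and $\gamma'$ are reduced then so is
$\gamma*\gamma'$, unless some initial arc of $\gamma'$ retraces a final arc
of $\gamma$. Indeed a tree-like arc must contain the junction, and its two
parts, one of them reversed, are reduced paths with the same signature.

Now let $\gamma$ be reduced and non-constant, and let $\eta$ be its longest
initial arc which is retraced by a final arc. This arc ends before the
midpoint, since otherwise $\gamma$ would be tree-like. Hence
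$\gamma=\eta*\gamma_0*\eta^{-1}$, where $\gamma_0$ is non-constant and
$\gamma_0*\gamma_0$ is reduced. We call $\gamma_0$ the \emph{core} of
$\gamma$.

The trace of $X$ only contributes an exponential factor to $U_X$. The
traceless Hermitian $2\times2$ matrices, with the operator norm, form a
three-dimensional Euclidean space, which we denote by $\R^3$.

\begin{theorem}\label{tree}
If $X$ is a path in $\R^3$ then $v(U_X)$ is the length of the reduction of
$X$. Two such paths have the same transfer matrix if and only if they have
the same reduction.
\end{theorem}

\Proof If $M\in\cG$ has determinant $1$ then $|M|=v(M)$ and
$v(\wedge^2M)=0$. Let $N_0,\dots,N_3$ be four such matrices, with mutual
distances $d_{ij}$. Applying Lemma~\ref{aval} to $N_3N_2^{-1}$,
$N_2N_1^{-1}$ and $N_1N_0^{-1}$ gives
\[
d_{13}+d_{02}\le\max\{d_{03}+d_{12},\ d_{23}+d_{01}\}.
\]
A metric space satisfying this four point condition embeds isometrically in
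an $\R$-tree, \cite{chi}.

We may assume that $X$ is reduced. The transfer matrices $M_t$ of its initial
arcs trace out a continuous curve in this tree, and $X(t)=M_t'(0)$ is a
continuous function of $M_t$ by (\ref{lower}). If $M_s=M_t$ with $s<t$, then
the restriction of $X$ to $[s,t]$ is tree-like, which is impossible. The
curve is therefore injective, and an injective curve in an $\R$-tree is a
geodesic. Hence, for every partition of the parameter interval,
\[
v(U_X)=\sum_jd(M_{t_j},M_{t_{j+1}})\ge\sum_j\|X(t_{j+1})-X(t_j)\|.
\]
So $v(U_X)$ is at least the length of $X$, and (\ref{upper}) gives equality.
The second statement follows by applying the first to $X*Y^{-1}$.

\medskip
For a unit vector $u\in\C^2$ we put $\sigma_u:=2uu^*-I\in\R^3$.

\begin{theorem}\label{two}
Let $B$ be any integrable Hermitian $2\times2$ coefficient, and let $X$ be
the reduction of the traceless part of its path.
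\begin{itemize}
\item[\rm(i)] Impose the Dirichlet conditions given by unit vectors $u$ and
$w$. Remove from $X$ its longest initial segment parallel to $\pm\sigma_u$,
and from the remainder its longest final segment parallel to $\pm\sigma_w$.
Let $\ell$ be the length left over. If $\ell>0$ then
\begin{equation}
N(E)=2\ell E/\pi+o(E).\label{twoasy}
\end{equation}
If $\ell=0$ then the spectrum is empty or equal to $\C$, according as
$\langle u,w\rangle\ne0$ or $\langle u,w\rangle=0$.
\item[\rm(ii)] Impose periodic conditions, and suppose that $\tr B=0$. If
$X$ is constant then the spectrum is $\C$. Otherwise (\ref{twoasy}) holds
with $\ell$ the length of the core of $X$, and $v(\tr U)=\ell$.
\end{itemize}
\end{theorem}

\Proof In (i), the trace and the two segments only multiply $F$ by an
exponential. We may therefore take $F=\langle U_Yu,w\rangle$, where $Y$ is
the path left over. This settles the case $\ell=0$.

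If $\ell>0$, then the path made up of the segment $\sigma_u$, then $Y$, then
the segment $\sigma_w$, is reduced. Theorem~\ref{tree} gives
\[
v(\rme^{z\sigma_w}U_Y\rme^{z\sigma_u})=\ell+2.
\]
Take orthonormal bases beginning with $u$ and with $w$. One entry of this
matrix is then $\rme^{2z}F$, and the other three have mean type at most
$\ell$. Hence $v(F)=\ell$. The same argument for $-Y$ gives
$v(\check F)=\ell$, and we apply (d).

In (ii) we have $F=2-\tr U$, which vanishes if $X$ is constant. Otherwise we
may replace $X$ by its core, since this conjugates $U$.
Theorem~\ref{tree} then gives $v(U)=\ell$ and $v(U^2)=2\ell$. The identity
$U^2=(\tr U)U-I$ forces $v(\tr U)=\ell$. Thus $v(F)=\ell$, and similarly
$v(\check F)=\ell$.

\begin{example}
Let $\phi$ be any real measurable function, and put
\[
A(x)=B(x)=\left[\begin{array}{cc}\cos\phi(x)&\sin\phi(x)\\
\sin\phi(x)&-\cos\phi(x)\end{array}\right].
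\]
The path of $B$ is the plane curve $\int\rme^{i\phi}$. For generic Dirichlet
conditions, $N(E)\sim2(\beta-\alpha)E/\pi$ if and only if this curve is
reduced. The formula holds for every simple curve, however wildly its tangent
oscillates.
\end{example}

\section{Signature Problems}

Let $V$ be a finite-dimensional real normed space. We give each
$V^{\otimes m}$ any norm which lies between the injective and projective
norms. For a tensor series $g=(1,g_1,g_2,\dots)$ we put
\[
\Lambda(g):=\limsup_{m\to\infty}\big(m!\,\|g_m\|\big)^{1/m}.
\]
If $R$ is a linear map from $V$ to square matrices, we define $g(R)$ by
replacing each $y_1\otimes\dots\otimes y_m$ by $R(y_m)\cdots R(y_1)$ and
summing over $m$. Then $g_\gamma(zR)$ is the transfer matrix of the path
$R\gamma$, so the signature may be regarded as the transfer matrix of all
these systems at once.

The series $g$ is \emph{group-like} if $\Delta g=g\otimes g$, where $\Delta$
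is the algebra homomorphism with $\Delta y=y\otimes1+1\otimes y$ for
$y\in V$. Every signature is group-like. Equivalently, a product of two
iterated integrals is the sum of their shuffles.

Theorem~\ref{tree} already yields the length conjecture for the projective
norm over $\R^3$. To reach all norms we use a transform supported on the real
line in place of the tree.

\begin{theorem}\label{length}
If $\gamma$ is a reduced path of length $\ell$ then
$\Lambda(g_\gamma)=\ell$.
\end{theorem}

\Proof The projective norm of $g_m$ is at most $\ell^m/m!$. It is therefore
enough to prove that $\Lambda:=\Lambda(g_\gamma)\ge\ell$ for the injective
norm.

By a word we mean a tensor product of covectors of norm one. Pairing words
with the signature of $\gamma|_{[0,t]}$ gives functions of $t\in[0,\ell]$.
Their linear span contains the constants, and is an algebra by the shuffle
identity. It separates points because $\gamma$ is reduced. By the
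Stone--Weierstrass theorem it is dense in $C[0,\ell]$.

Fix a partition $0=a_0<a_1<\dots<a_{r+1}=\ell$, and choose unit covectors
$\xi_j$ such that
\[
\xi_j(\gamma(a_{j+1})-\gamma(a_j))=\|\gamma(a_{j+1})-\gamma(a_j)\|.
\]
On the simplex $0=t_0<t_1<\dots<t_{r+1}=\ell$ define
\[
\Phi(t_1,\dots,t_r):=\sum_{j=0}^r\xi_j(\gamma(t_{j+1})-\gamma(t_j)).
\]
Given $f_j\in C[0,\ell]$ and unit covectors $\eta_j$, let $\mu$ be the image
under $\Phi$ of the signed measure
$\prod_{j=1}^rf_j(t_j)\,\eta_j({\rm d}\gamma(t_j))$ on the simplex. We claim
that $\mu$ is supported in $[-\Lambda,\Lambda]$.

The measure $\mu$ is multilinear in the $f_j$, and continuous in them for the
total variation norm. We may therefore assume that each $f_j$ comes from a
word. Let $k-r$ be the total length of these words. We have
\[
\frac{\Phi^m}{m!}=\sum_{m_0+\dots+m_r=m}\ \prod_{j=0}^r
\frac{\{\xi_j(\gamma(t_{j+1})-\gamma(t_j))\}^{m_j}}{m_j!},
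\]
and the $j$th factor is the iterated integral of $\xi_j^{\otimes m_j}$ over
$[t_j,t_{j+1}]$. Each of the at most $(m+1)^r$ terms thus contributes to
$\int y^m\rmd\mu/m!$ an integral over $m+k$ partially ordered times, of which
$m+r$ are already totally ordered. On specifying the positions of the other
times, this integral splits into at most $(m+k)^k$ pairings of $g_{m+k}$ with
words. Hence
\[
\Big|\int y^m\rmd\mu(y)\Big|\le m!\,(m+1)^r(m+k)^k\,\|g_{m+k}\|.
\]
It follows that the Cauchy transform of $\mu$ extends analytically to the
exterior of the disc of radius $\Lambda$. The Stieltjes inversion formula now
proves the claim.

Since $\gamma$ is not constant on any interval, we can choose $f_j$ supported
arbitrarily near $a_j$, and $\eta_j$, such that
$\int f_j\,\eta_j({\rm d}\gamma)\ne0$. The total mass of $\mu$ is the product
of these numbers, and its support lies arbitrarily near
$\Phi(a_1,\dots,a_r)$. Therefore
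\[
\sum_j\|\gamma(a_{j+1})-\gamma(a_j)\|=\Phi(a_1,\dots,a_r)\le\Lambda,
\]
and we take the supremum over partitions.

\begin{note}
By \cite{cln,bg1}, the upper limit defining $\Lambda(g_\gamma)$ is a limit
for the injective norm, and so by Theorem~\ref{length} it is a limit for all
our norms. The proof above applies unchanged in a Banach space, to any
rectifiable path of which no non-constant arc has trivial signature.
\end{note}

Our next result is a theorem of Paley--Wiener type. Its proof measures
distance by commutators, following Connes \cite{con}, and tests signatures
by unitary representations, following \cite{cl}.

\begin{theorem}\label{pw}
A tensor series $g$ is the signature of a rectifiable path if and only if it
is group-like and $\Lambda(g)<\infty$. The least length of such a path is
$\Lambda(g)$.
\end{theorem}

\Proof Necessity is clear, and the last statement follows from
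Theorem~\ref{length}. Since $V$ is finite-dimensional, the finiteness of
$\Lambda:=\Lambda(g)$ does not depend on the norms, and we use the projective
ones. We then have $\|g(R)\|\le\sum_m\|g_m\|\,\|R\|^m$, so $g(R)$ is an
entire function of $R$.

The map $R\mapsto g(R)$ respects direct sums, intertwining operators and
complex conjugation. Because $g$ is group-like, it also satisfies
\[
g(R\otimes I+I\otimes R')=g(R)\otimes g(R').
\]
Suppose that $R$ takes skew-Hermitian $p\times p$ values. Then
$\sum_ie_i\otimes e_i$ is annihilated by $R\otimes I+I\otimes\overline R$, so
it is fixed by $g(R)\otimes\overline{g(R)}$. This says that $g(R)$ belongs to
the unitary group ${\rm U}(p)$.

Let $\rho$ be the representation of ${\rm U}(p)$ on $L^2({\rm U}(p))$ by left
translations. Let $\cH_m$ be the finite-dimensional invariant subspace of
polynomials of degree at most $m$ in the matrix entries and their conjugates,
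and let $R_0$ be the restriction of ${\rm d}\rho\circ R$ to $\cH_m$. The
space $\cH_m$ is a quotient of a direct sum of tensor products of the standard
representation and its conjugate. The properties just listed therefore give
\begin{equation}
g(R_0)=\rho(g(R))\quad\mbox{on }\cH_m.\label{funct}
\end{equation}

Let $\phi$ be a real continuous function on ${\rm U}(p)$ such that
\begin{equation}
|\phi(\rme^{R(y)}x)-\phi(x)|\le\|y\|\quad
\mbox{for all $x$ and all $y\in V$.}\label{horiz}
\end{equation}
Let $\Phi$ be the compression to $\cH_m$ of multiplication by $\phi$.
Compressing (\ref{horiz}) and differentiating at $y=0$ shows that the
Hermitian operators $R_1(y):=[\Phi,R_0(y)]$ satisfy $\|R_1(y)\|\le\|y\|$. The
function
\[
M(z):=g(R_0+zR_1)\,g(R_0)^{-1}
\]
is unitary for imaginary $z$ and has exponential type at most $\Lambda$. By
(\ref{lower}), $\|M'(0)\|\le\Lambda$. On the other hand, differentiation of
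$g(\rme^{z\Phi}R_0\rme^{-z\Phi})=\rme^{z\Phi}g(R_0)\rme^{-z\Phi}$ at $z=0$
gives
\[
M'(0)=\Phi-g(R_0)\,\Phi\,g(R_0)^{-1}.
\]
By (\ref{funct}) this is the compression of multiplication by
$\phi(x)-\phi(g(R)^{-1}x)$. The union of the $\cH_m$ is dense, so the last
function is bounded by $\Lambda$. In particular
$\phi(g(R))\le\phi(I)+\Lambda$.

We apply this to
\[
\phi(x):=\inf_\gamma\{{\rm length}(\gamma)+c\,\|x-g_\gamma(R)\|\},
\]
where $c>0$. This function is continuous and vanishes at $I$. It satisfies
(\ref{horiz}), as one sees by appending a segment to $\gamma$. Letting
$c\to\infty$, we obtain paths $\gamma_j$ of length at most $\Lambda+o(1)$
such that $g_{\gamma_j}(R)\to g(R)$.

The map $\gamma\mapsto g_\gamma(R)$ is continuous under uniform convergence
with bounded Lipschitz constants. By the Arzel\`a--Ascoli theorem, the set
$\Gamma(R)$ of $\Lambda$-Lipschitz paths on $[0,1]$ which start at $0$ and
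satisfy $g_\gamma(R)=g(R)$ is therefore compact and non-empty. Since
$\Gamma(R\oplus R')=\Gamma(R)\cap\Gamma(R')$, some $\gamma$ belongs to all of
these sets. By analytic continuation $g_\gamma(R)=g(R)$ for all complex $R$.
Taking $R(y)$ to have subdiagonal entries $\xi_1(y),\dots,\xi_m(y)$, and all
other entries zero, shows that $g_\gamma$ and $g$ have the same pairing with
every word.

\medskip
We finish with the problem of Lyons and Sidorova, which reduces to the
periodic case of Theorem~\ref{two}. We call a tensor series $f$ \emph{entire}
if $\|f_m\|^{1/m}\to0$. The entire series form an algebra, which contains all
signatures.

\begin{theorem}
The series $\log g_\gamma$ is entire if and only if the reduction of $\gamma$
is constant or has the form $\eta*\gamma_0*\eta^{-1}$ with $\gamma_0$ a
straight segment.
\end{theorem}

\Proof Conjugating $g_\gamma$ by a signature conjugates its logarithm, and
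the logarithm of the signature of a segment is a vector. The condition is
therefore sufficient. For necessity we may assume that $\gamma$ is
non-constant and is its own core.

The set of differences of points on $\gamma*\gamma$ is a Lipschitz image of a
square. A non-zero vector imposes three linear conditions on a linear map
$R:V\to\R^3$ which annihilates it. So the maps which annihilate some non-zero
difference form a set of measure zero. Take any other $R$. It is a
homeomorphism on the range of $\gamma*\gamma$, so $X:=R\gamma$ is reduced and
is its own core. If $\ell$ is its length, then Theorem~\ref{two} gives
$v(\tr U_X)=\ell$.

The function $G(z):=(\log g_\gamma)(zR)$ is entire, and $\rme^G=U_X$. Since
$\det U_X=1$ and $G(0)=0$, it is traceless. Its eigenvalues are
$\pm\sqrt{q(z)}$, where $q:=-\det G$ is entire. The bound
$\|U_X(z)\|\le\rme^{\ell|z|}$ gives $|\Re\sqrt q|\le\ell|z|$, and hence
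$\Re q\le\ell^2|z|^2$. By the Borel--Carath\'eodory inequality, $q$ is a
polynomial of degree at most two.

Let $a$ be the distance between the ends of $X$. Since $G'(0)$ is the
difference of these ends, $q(z)=a^2z^2$. Thus $\tr U_X(z)=2\cosh(az)$, and so
$\ell=a$. This means that $X$ is a straight segment. As this holds for almost
every $R$, the range of $\gamma$ contains no three non-collinear points. Being
reduced, $\gamma$ is a segment.

\begin{thebibliography}{99}
\bibitem{ad} D.~Z. Arov and H. Dym, \emph{Bitangential Direct and Inverse
Problems for Systems of Integral and Differential Equations}, Cambridge Univ.
Press, 2012.
\bibitem{bg1} H. Boedihardjo and X. Geng, A non-vanishing property for the
signature of a path, C. R. Math. 357 (2019) 120--129.
\bibitem{bg2} H. Boedihardjo and X. Geng, $SL_2(\R)$-developments and
signature asymptotics for planar paths with bounded variation, Rev. Mat.
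Iberoam. 39 (2023).
\bibitem{bgly} H. Boedihardjo, X. Geng, T. Lyons and D. Yang, The signature of
a rough path: uniqueness, Adv. Math. 293 (2016) 720--737.
\bibitem{bgw} H. Boedihardjo, X. Geng and S. Wang, Cartan's path development,
the logarithmic signature and a conjecture of Lyons--Sidorova, preprint, 2025.
\bibitem{bm} W. Bordeaux Montrieux, Loi de Weyl presque s\^ure pour un
syst\`eme diff\'erentiel en dimension 1, arXiv:0903.0846.
\bibitem{bms} W. Bordeaux Montrieux and J. Sj\"ostrand, Almost sure Weyl
asymptotics for non-self-adjoint elliptic operators on compact manifolds,
arXiv:0903.2937.
\bibitem{db} L. de Branges, \emph{Hilbert Spaces of Entire Functions},
Prentice-Hall, 1968.
\bibitem{bro} M.~S. Brodskii, \emph{Triangular and Jordan Representations of
Linear Operators}, Amer. Math. Soc., 1971.
\bibitem{cln} J. Chang, T. Lyons and H. Ni, Super-multiplicativity and a lower
bound for the decay of the signature of a path of finite length, C. R. Math.
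356 (2018) 720--724, and corrigendum.
\bibitem{cl} I. Chevyrev and T. Lyons, Characteristic functions of measures on
geometric rough paths, Ann. Probab. 44 (2016) 4049--4082.
\bibitem{chi} I. Chiswell, \emph{Introduction to $\Lambda$-trees}, World
Scientific, 2001.
\bibitem{con} A. Connes, Compact metric spaces, Fredholm modules, and
hyperfiniteness, Ergodic Theory Dynam. Systems 9 (1989) 207--220.
\bibitem{dav} E.~B. Davies, Eigenvalues of an elliptic system, Math. Z. 243
(2003) 719--743.
\bibitem{gi} O. Goldman and N. Iwahori, The space of $p$-adic norms, Acta
Math. 109 (1963) 137--177.
\bibitem{gs} M. Goldstein and W. Schlag, H\"older continuity of the integrated
density of states for quasi-periodic Schr\"odinger equations and averages of
shifts of subharmonic functions, Ann. of Math. 154 (2001) 155--203.
\bibitem{hl} B. Hambly and T. Lyons, Uniqueness for the signature of a path of
bounded variation and the reduced path group, Ann. of Math. 171 (2010)
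109--167.
\bibitem{ish} Kh.~K. Ishkin, A localization criterion for the spectrum of the
Sturm--Liouville operator on a curve, St. Petersburg Math. J. 28 (2017).
\bibitem{lax} P.~D. Lax, Translation invariant spaces, Acta Math. 101 (1959)
163--178.
\bibitem{lev} B.~Ya. Levin, \emph{Lectures on Entire Functions}, Amer. Math.
Soc., 1996.
\bibitem{ls} T. Lyons and N. Sidorova, On the radius of convergence of the
logarithmic signature, Illinois J. Math. 50 (2006) 763--790.
\bibitem{lx} T. Lyons and W. Xu, Hyperbolic development and inversion of
signature, J. Funct. Anal. 272 (2017) 2933--2955.
\bibitem{pot} V.~P. Potapov, The multiplicative structure of $J$-contractive
matrix functions, Trudy Moskov. Mat. Obshch. 4 (1955) 125--236.
\bibitem{ps} A. Pressley and G. Segal, \emph{Loop Groups}, Oxford Univ. Press,
1986.
\end{thebibliography}
\end{document}
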